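# Perfect Completeness from Unique Games: Optimal Hardness for Satisfiable NAE-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Unique Games Conjecture (UGC), used as a black box, yields tight hardness of approximation for *perfectly satisfiable* instances. For MAX NAE-SAT and hypergraph colouring, with any finite set of clause sizes at least 3, the basic semidefinite program (SDP) is optimal on satisfiable instances. The threshold for satisfiable NAE-3-SAT is exactly $\frac{3}{2\pi}\arccos(-\frac13)\approx0.91226$, and satisfiable NAE-SAT has no $7/8$-approximation. We also improve the hardness of satisfiable Boolean $k$-CSP from $2^{\tilde O(k^{1/3})}/2^k$ to $O(k^3/2^k)$. The main step shows that UGC implies a strong form of the Covering Unique Games Conjecture of Dinur and Kol, with two labelings. Our reductions are deterministic and disjunctive.

## 1. Introduction

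Raghavendra [Rag08] proved that, under Khot's UGC [Kho02], the basic SDP gives the best approximation for every constraint satisfaction problem (CSP). His theorem says nothing about satisfiable instances. Satisfiable unique games are easy, and the usual reductions inherit the errors of the game. The approximability of satisfiable CSPs remains largely open [BKM25].

MAX NAE-SAT is a basic example. Brakensiek, Huang, Potechin and Zwick [BHPZ] proved under UGC that it has no $7/8$-approximation. They state their conjectures for "satisfiable, or almost satisfiable" instances, but their hardness result covers only the almost satisfiable case. We prove that the two thresholds coincide.

### Conventions

A *unique game* is a list of edges $(u,v,\pi)$, where $\pi$ is a permutation of $[K]$. A labeling $\sigma$ satisfies the edge if $\sigma(v)=\pi(\sigma(u))$. The value $\mathrm{val}$ is the largest fraction of edges satisfied by a labeling. UGC asserts that for all $\varepsilon,\delta>0$ there is $K$ for which distinguishing $\mathrm{val}\ge1-\varepsilon$ from $\mathrm{val}\le\delta$ is NP-hard.

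A proof of UGC has been announced by OpenAI [OAI26a]. We use only the statement. Granting that proof, the hypothesis can be dropped from all our theorems.

We call a promise problem **hard** if a deterministic polynomial-time algorithm maps each 3-CNF formula to a nonempty list of instances such that:

- if the formula is satisfiable, at least half of the instances are YES instances;
- otherwise, all of them are NO instances.

A polynomial-time algorithm for a hard problem implies P = NP. A hard problem is also NP-hard under randomized many-one reductions with one-sided error.

### Results

Fix $q\ge2$ and a finite set of clause sizes, all at least 3. A clause on distinct variables $x_1,\dots,x_k\in\mathbb Z_q$ requires that $x_1+s_1,\dots,x_k+s_k$ be not all equal. Either arbitrary shifts $s_j$ are allowed, which for $q=2$ are negations, or all shifts are zero, which gives hypergraph $q$-colouring. Call any such problem $\Lambda$ an *NAE problem*. Clause weights are rational and sum to 1. Put
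$$\alpha(\Lambda)=\lim_{\varepsilon\downarrow0}\ \inf\{\mathrm{opt}(I): I\in\Lambda,\ \mathrm{sdp}(I)\ge1-\varepsilon\},$$
where $\mathrm{sdp}$ is the value of the basic SDP, recalled in Section 5.3. For every $\eta>0$, polynomial-time SDP rounding achieves value $\alpha(\Lambda)-\eta$ whenever the optimum is close enough to 1 [Rag08, RS09].

**Theorem 1.** *Assume UGC. For every NAE problem $\Lambda$ and every $\eta>0$, it is hard to distinguish $\mathrm{opt}=1$ from $\mathrm{opt}\le\alpha(\Lambda)+\eta$. Explicitly, the following gaps are hard.*

*(a) For Boolean NAE-3-SAT, even without negations: $1$ versus $\frac3{2\pi}\arccos(-\frac13)+\eta$.*

*(b) For Boolean NAE-$\{3,5\}$-SAT: $1$ versus $\frac{3(\sqrt{21}-4)}2+\eta$.*

**Theorem 2.** *Assume UGC. For every $k\ge3$ there is a predicate $R\subseteq\{0,1\}^k$ with $|R|=O(k^3)$ such that, for every $\eta>0$, it is hard to distinguish $\mathrm{opt}=1$ from $\mathrm{opt}\le|R|/2^k+\eta$ for the CSP whose constraints apply $R$ to literals.*

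Both theorems follow from a general transfer theorem for dictatorship tests (Theorem 4.1), which rests on the next result. Write $\partial\sigma$ for the set of endpoints of edges violated by $\sigma$.

**Theorem 3.** *Assume UGC. For every $\delta>0$ and integer $r\ge0$ there is $K$ such that the following cases are hard to distinguish, for regular bipartite unique games on $K$ labels.*

- *YES: there are labelings $\sigma_0,\sigma_1$ with $\mathrm{dist}(\partial\sigma_0,\partial\sigma_1)>r$ in the constraint graph.*
- *NO: $\mathrm{val}\le\delta$.*

For $r=0$, the YES case says that at each vertex one of the two labelings satisfies every incident edge. This is the Covering Unique Games Conjecture of Dinur and Kol [DK13], under our reductions and with the least possible number of labelings.

### Previous results

The table lists the best bounds known to me for satisfiable instances.

| Problem | Algorithm | Previous hardness | This paper |
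|---|---|---|---|
| NAE-3-SAT | $0.91226$ [Zwi98] | $15/16$ ([Hås01]; see [BL26, App. A]) | $0.91226$, tight |
| 2-colouring 3-uniform hypergraphs | $0.91226$ [Zwi98] | $19/20$ [Gur04] | $0.91226$, tight |
| NAE-SAT with sizes $3,\dots,k$, for $k\ge5$ | $\alpha(\Lambda)$ | $7/8$ [Hås01] | $\alpha(\Lambda)<0.8739$, tight |
| Boolean $k$-CSP | $(k+1)/2^k$ [Tre00] | $2^{\tilde O(k^{1/3})}/2^k$ [Hua14] | $O(k^3/2^k)$ |

More was known under conjectures that have perfect completeness built in. The Rich 2-to-1 Conjecture turns connected dictatorship tests into hardness results, and gives $O(k/2^k)$ for $k$-CSP [BKLM]. The V Label Cover Conjecture gives $O(k^2/2^k)$ [BG21]. To my knowledge both conjectures remain open, despite the recent perfect-completeness results for 2-to-1 and 4-to-1 games [OAI26b, FMW26].

We do not prove those conjectures. Our method does not cover all CSPs, and we do not evaluate $\alpha(\Lambda)$ for mixed clause sizes.

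### Outline

Section 2 first gives the violated edges of a game small operator norm. It then makes them sparse along every long path, and finally repairs them using the geometry of trees.

In Section 4 the honest proof moves gradually from $\sigma_0$ to $\sigma_1$. Each long-code query carries time stamps that tell it when to switch. The stamps make the variables of each constraint switch in an order that keeps the constraint satisfied. This order is hidden at one of many scales, so a cheating proof cannot exploit it.

## 2. Two labelings with distant errors

A *$\Delta$-regular game* on $V$ has edges $(v,P_iv,\pi_{i,v})$, where $P_1,\dots,P_\Delta$ are permutations of $V$. By König's theorem, every game with all in-degrees and out-degrees $\Delta$ has this form. Let $A$ be its doubly stochastic transition matrix, and let $E_\sigma\le A$ be the part contributed by the edges that $\sigma$ violates. Let $\mathrm{val}_2$ be the two-prover value, in which tails and heads use separate labelings.

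We use two facts about the operator norm of nonnegative matrices. It is monotone in the entries. Its square is at most the largest row sum times the largest column sum.

### 2.1 Errors of small norm

**Lemma 2.1.** *Assume UGC. For all $\delta_0,\eta\in(0,1)$ there are $K,\Delta$ such that it is NP-hard to distinguish $\Delta$-regular games on $K$ labels that have a labeling with $\|E_\sigma\|\le\eta$ from those with $\mathrm{val}_2\le\delta_0$.*

*Proof.* Replace each vertex of a unique game by an expander of equality constraints [Din07, Lemma 4.1]. This gives absolute constants $d$ and $c>0$ such that, for every $\varepsilon>0$, distinguishing $\mathrm{val}(G_0)\ge1-\varepsilon$ from $\mathrm{val}(G_0)\le1-c$ is NP-hard for games $G_0$ on undirected $d$-regular graphs.

Choose, in order, a rational $\beta>0$, an integer $m$ and a rational $\gamma>0$ with
$$\beta\le\min(\delta_0,\eta)/3,\qquad(1-\beta/2)^m\le\eta/3,\qquad4m\sqrt\gamma\le\eta/3 .$$

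The *lazy game* follows a random edge of $G_0$ with probability $\gamma$. Otherwise it stays put and tests equality. In the NO case, two labelings that disagree on a $p$ fraction of the vertices fail with probability at least $(1-\gamma)p+\gamma(c-p)\ge\gamma c$. By Rao's theorem [Rao11], the $t$-fold repetition has two-prover value $\exp(-\Omega(\gamma^2c^2t))$, whatever the alphabet. Choose $t$ to make this at most $\delta_0/(2m)$, and then put $\varepsilon=\gamma/(td)$.

*Construction.* A *row* is a $t$-tuple of vertices of $G_0$. Let $W$ be the transition matrix of the repeated lazy game. Let $X$ be that of a constant-degree expander on the rows, with nontrivial eigenvalues at most $\sqrt\gamma$ in absolute value. A *row step* follows the repeated game with probability $1-\beta$. With probability $\beta$ it *jumps* along $X$, with the identity constraint. Its transition matrix $A_1=(1-\beta)W+\beta X$ is symmetric.

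A vertex of the new game is an $m$-tuple of rows. A label is a pair $(i,a)$, where $i\in[m]$ is an *address* and $a$ is a label of the repeated game. An edge consists of $m$ independent row steps, with permutations $\pi_1,\dots,\pi_m$, and maps $(i,a)$ to $(i,\pi_i(a))$. Duplicating edges makes this a $\Delta$-regular game for a constant $\Delta$.

*NO case.* The row addressed at the tail jumps with probability $\beta$. For a fixed $i$, consider the event that both ends have address $i$, row $i$ does not jump, and the edge is satisfied. Fixing the steps of the other rows gives a strategy for the repeated game, so this event has probability at most $\delta_0/(2m)$. Hence $\mathrm{val}_2\le\beta+\delta_0/2\le\delta_0$.

*YES case.* Fix a labeling of $G_0$ of value at least $1-\varepsilon$. Call a row *bad* if it contains an endpoint of a violated edge, and *good* otherwise. At most a $td\varepsilon=\gamma$ fraction of the rows are bad. Let $\Pi$ be the coordinate projection onto bad rows, and let $\Pi'=I-\Pi$.

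Writing $X$ as the averaging operator plus an operator of norm at most $\sqrt\gamma$ gives $\|\Pi X\|\le2\sqrt\gamma$. The matrix $\Pi W\Pi'$ has row sums at most $\gamma$, because any given offending entry must move. Its column sums are at most 1. Therefore
$$\|\Pi A_1\Pi'\|\le2\sqrt\gamma,\qquad\|\Pi A_1\Pi\|\le1-\beta+2\beta\sqrt\gamma\le1-\beta/2 .$$

Let $\sigma$ address the first good row and label it by the fixed labeling. If there is no good row, choose any label. Every violated edge is of one of three kinds.

1. All rows are bad at both ends. These edges have norm at most $\|\Pi A_1\Pi\|^m\le\eta/3$.
2. Some row is good at one end and bad at the other. These edges are dominated by a sum of $2m$ tensor products, each with one factor $\Pi A_1\Pi'$ or $\Pi'A_1\Pi$ and all other factors $A_1$. The norm is at most $4m\sqrt\gamma\le\eta/3$.
3. Both ends have the same first good row, and it jumps. These edges have row and column sums at most $\beta\le\eta/3$.

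Thus $\|E_\sigma\|\le\eta$. ∎

### 2.2 Errors sparse on every path

The next construction is a variant of the zig-zag product [RVW02].

**Lemma 2.2.** *For every $\delta\in(0,1)$ and integer $Q\ge1$ there are $\delta_0,\eta>0$ with the following property. For fixed $K$ and $\Delta$, a polynomial-time algorithm maps a $\Delta$-regular game $G$ to an integer $L$ and a nonempty list of pairs $(G^\circ,G^*)$. Here $G^\circ$ is a game on a simple graph. The game $G^*$ is regular and bipartite, has the same vertices, and its edges are three-edge walks of $G^\circ$ with the composed permutations. Moreover:*

*(a) If $\mathrm{val}_2(G)\le\delta_0$, then every $G^*$ has value at most $\delta$.*

*(b) If $\|E_\sigma\|\le\eta$ for some $\sigma$, then at least half of the games $G^\circ$ have a labeling that violates at most $L/Q$ edges on every nonbacktracking walk of length $L$.*

*Proof.* Let $G$ have vertex set $V$ of size $n$. Put $\lambda=\delta/20$ and $L=\lceil\log_2n\rceil+L_0$, where $L_0\ge2$ is a large constant depending on $\Delta$.

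By [LPS88] there are constants $D,C\ge2$, depending only on $\lambda$, and a polynomial-time constructible connected $(D+1)$-regular bipartite graph $H$ with these properties:

- its girth exceeds $L$;
- it has at most $C^L$ paths of length $L$;
- its normalized eigenvalues other than $\pm1$ are at most $\lambda$ in absolute value.

Set $\delta_0=\delta\lambda^4/6$ and $\eta=(16C)^{-Q}$.

Fix a perfect matching $M$ of $H$, oriented from left to right. Let $A'$ be the normalized adjacency operator of $H-M$. It is entrywise at most twice that of $H$. So, with expectation norms,
$$\|A'f\|_2^2\le8(\mathbb Ef)^2+4\lambda^2\|f\|_2^2\qquad\text{for }f\ge0.\tag{1}$$

*Construction.* Given a colouring $\chi:M\to[\Delta]$, define $G^\circ$ on $V\times V(H)$ with two kinds of edges.

- A *cloud edge* joins $(v,h)$ to $(v,h')$ for each edge $hh'$ of $H-M$. It has the identity constraint.
- A *crossing edge* joins $(v,h)$ to $(P_iv,h')$ for each $(h,h')\in M$ of colour $i$. It has constraint $\pi_{i,v}$.

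This graph is a covering graph of $H$. The edges of $G^*$ are the walks made of a cloud edge, a forward crossing edge and a cloud edge. So $G^*$ is bipartite and $D^2$-regular.

Encode a colour by $\lceil\log_2\Delta\rceil$ bits, reduced modulo $\Delta$. Uniform bits give each colour probability at most $2/\Delta$. Draw the bits from an almost independent sample space [NN93] in which those of any $L$ matching edges are within $\varepsilon_1=C^{-L}/8$ of uniform in total variation. As $L=O(\log n)$, this space can be listed in polynomial time.

Discard every colouring in which some colour has frequency above $3/\Delta$. By Chebyshev's inequality, the discarded fraction is at most $\Delta^3(1/|M|+2\varepsilon_1)$, which is at most $1/4$ for large $L_0$. Output the games of the remaining colourings.

*(a)* Fix a labeling of $G^*$. Let $f_{v,a}(h)$ indicate that $(v,h)$ has label $a$, and put $g_{v,a}=A'f_{v,a}$. The satisfied fraction is
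$$\mathbb E\sum_a g_{v,a}(h)\,g_{v',\pi(a)}(h'),$$
averaged over crossing edges from $(v,h)$ to $(v',h')$ with constraint $\pi$.

Call $a$ *heavy* for $v$ if $\mathbb Ef_{v,a}\ge\lambda^2$, and *light* otherwise. By (1), $\sum_{a\text{ light}}\|g_{v,a}\|_2^2\le12\lambda^2$. Restricting $h$ to one side of $H$ costs a factor 2. By Cauchy–Schwarz, the terms with $a$ light for $v$ contribute at most $\sqrt{24}\,\lambda\le5\lambda$. The same holds for the terms with $\pi(a)$ light for $v'$.

Each vertex has at most $\lambda^{-2}$ heavy labels. Choosing heavy labels at random shows that at most a $\delta_0\lambda^{-4}$ fraction of the edges of $G$ map a heavy label to a heavy label. The remaining terms therefore contribute at most $3\delta_0\lambda^{-4}$. The total is at most $\delta$.

*(b)* Label $(v,h)$ by $\sigma(v)$. Only crossing edges can be violated. A nonbacktracking walk of length $L$ projects to a path of $H$. Call a path *bad* if one of its $n$ lifts has more than $L/Q$ violated edges.

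Suppose first that the bits are independent. Fix a path, and fix a set of more than $L/Q$ of its matching edges. The expected number of lifts violated at all these edges is at most
$$2^L\,\mathbf 1^{\mathsf T}M_1\cdots M_\ell\mathbf 1\le2^Ln\,\eta^{L/Q}.$$
Here there is one factor for each matching edge of the path. It is $E_\sigma$ or $E_\sigma^{\mathsf T}$ for an edge in the set, and $A$ or $A^{\mathsf T}$ otherwise.

There are at most $2^L$ sets, and badness depends on at most $L$ colours. In our sample space, the probability that some path is bad is thus at most
$$C^L\bigl(4^Ln\,\eta^{L/Q}+\varepsilon_1\bigr)=n4^{-L}+\tfrac18\le\tfrac14 .$$
So at least half of all colourings are retained and have no bad path. ∎

### 2.3 Repairing sparse errors

The next proof uses a weighted form of the classical circumcentre construction. It is close in spirit to the theory of optimal Lipschitz maps between trees [FM11].

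**Lemma 2.3.** *Suppose a labeling $\sigma$ of a unique game on a finite simple graph violates at most $L/Q$ edges on every nonbacktracking walk of length $L$. Then there are labelings $\sigma_0,\sigma_1$ with $\mathrm{dist}(\partial\sigma_0,\partial\sigma_1)\ge Q/8-2$.*

*Proof.* We may assume the graph is connected. Orient its edges arbitrarily. Lift the game, the orientation and $\sigma$ to the universal covering tree $\widetilde G$, with deck group $\Gamma$.

Contract all satisfied edges of $\widetilde G$. The result is a tree $\mathcal T$, which we regard as a complete metric space with edges of length 1. The group $\Gamma$ acts on $\mathcal T$ by isometries that preserve orientations, and the contraction map $\phi$ is equivariant. The distance $d(\phi x,\phi y)$ counts the violated edges between $x$ and $y$. Hence
$$d(\phi x,\phi y)\le d(x,y)/Q+L.\tag{2}$$

For a vertex $x$ of $\widetilde G$ and a point $p\in\mathcal T$, define
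$$\psi_x(p)=\sup_{y\in V(\widetilde G)}\bigl[d(p,\phi y)-d(x,y)/Q\bigr].$$
This function is nonnegative, finite by (2), and 1-Lipschitz in $p$.

If $o$ is the midpoint of $p$ and $p'$ in a tree, then every point $z$ satisfies
$$d(o,z)=\max\{d(p,z),d(p',z)\}-d(p,p')/2 .$$
Since $\psi_x(o)\ge\inf\psi_x$, it follows that
$$d(p,p')\le2\bigl(\max\{\psi_x(p),\psi_x(p')\}-\inf\psi_x\bigr).\tag{3}$$
So minimizing sequences are Cauchy, and $\psi_x$ has a unique minimizer $c_x$. By uniqueness, $x\mapsto c_x$ is equivariant.

For adjacent $x,x'$ we have $|\psi_x-\psi_{x'}|\le1/Q$. Thus $\psi_x(c_{x'})\le\inf\psi_x+2/Q$, and (3) gives
$$d(c_x,c_{x'})\le4/Q.\tag{4}$$

For each vertex $p$ of $\mathcal T$, let $\sigma^p$ be the unique labeling that satisfies every edge of $\widetilde G$ and agrees with $\sigma$ on $\phi^{-1}(p)$. We round $c_x$ to a vertex of $\mathcal T$ in two ways.

- Let $p_0(x)$ be the vertex nearest to $c_x$, with ties going to the tail of the edge.
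- Let $p_1(x)$ be $c_x$ if it is a vertex, and otherwise the tail of the edge containing it.

Put $\sigma_i(x)=\sigma^{p_i(x)}(x)$. Both labelings are $\Gamma$-invariant, so they descend to the original game.

If $\sigma_0$ violates an edge $xx'$, then $p_0(x)\ne p_0(x')$. The segment $[c_x,c_{x'}]$ then contains the midpoint of an edge, so $c_x$ is within $4/Q$ of a midpoint. Likewise, if $\sigma_1$ violates an edge at $y$, then $c_y$ is within $4/Q$ of a vertex. By (4),
$$\tfrac12\le8/Q+4\,d(x,y)/Q .$$
So $d(x,y)\ge Q/8-2$. This holds for all lifts, and therefore in the original graph. ∎

**Proof of Theorem 3.** Take $Q=24r+56$ and apply Lemmas 2.1 and 2.2. In the NO case every $G^*$ has value at most $\delta$.

In the YES case, Lemma 2.3 applies to at least half of the list. It gives two labelings whose violated edges are at distance at least $3r+5$ in $G^\circ$. An endpoint of a violated edge of $G^*$ is within $G^\circ$-distance 2 of a violated edge of $G^\circ$. Each edge of $G^*$ spans $G^\circ$-distance at most 3. So the distance in $G^*$ exceeds $r$. ∎

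## 3. Analytic tools

Let $\Sigma=\mathbb Z_q$, and let $\mathcal P\subset\mathbb R^q$ be the probability simplex. Extend a relation $R\subseteq\Sigma^k$ multilinearly by
$$R(p_1,\dots,p_k)=\sum_{z\in R}\prod_jp_j(z_j).$$
For $\mathcal P$-valued random variables,
$$\mathbb E\,|R(f_1,\dots,f_k)-R(g_1,\dots,g_k)|\le\sqrt q\sum_j\|f_j-g_j\|_2.\tag{5}$$

Let $\mu$ be a distribution on $\Sigma^k$ with uniform marginals. Draw independent tuples $z(1),\dots,z(K)$ from $\mu$, and write $z_j=(z_j(a))_{a\in[K]}$. For $f:\Sigma^K\to\mathcal P$ define
$$\mathrm{Acc}_{R,\mu}(f)=\mathbb E\,R(f(z_1),\dots,f(z_k)).$$

The noise operator $N_\gamma$ resamples each coordinate independently with probability $\gamma$. Using the Efron–Stein decomposition $f=\sum_Sf_S$, put
$$\mathrm{Inf}^\gamma_a(f)=\sum_{S\ni a}(1-\gamma)^{|S|}\|f_S\|_2^2 .$$
The square root of $\mathrm{Inf}_a^\gamma$ is a seminorm. For $\mathcal P$-valued $f$, each influence is at most 1 and their sum is at most $1/\gamma$.

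We use two standard results.

**Hypercontractivity** [OD14, Ch. 10]. For every finite probability space $\Omega$ and $\xi\in(0,1)$ there is $p>2$ such that $\|N_\xi\varphi\|_p\le\|\varphi\|_2$ for all $K$ and all $\varphi:\Omega^K\to\mathbb R$.

**Invariance** [MOO10, Mos10, IM12]. Fix $\mu$ as above, $\gamma,\eta>0$, and a Lipschitz function $\Psi:\mathbb R^{qk}\to\mathbb R$. For $f:\Sigma^K\to\mathcal P$, let $P(y)=\sum_{z\in\Sigma^K}N_\gamma f(z)\prod_ay(a,z(a))$. Independently for each $a$, let $(Y_j(a,c))_{j,c}$ be Gaussian with the same mean and covariance as $(\mathbf 1[z_j(a)=c])_{j,c}$. There is $\tau>0$, independent of $K$, such that $\max_a\mathrm{Inf}_a^\gamma(f)\le\tau$ implies
$$\bigl|\mathbb E\Psi(N_\gamma f(z_1),\dots,N_\gamma f(z_k))-\mathbb E\Psi(P(Y_1),\dots,P(Y_k))\bigr|\le\eta .$$
We always take $\Psi$ to be $R$ composed with the nearest-point projection onto $\mathcal P$ in each argument.

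We also need a conditional form of Mossel's smoothing lemma [Mos10].

**Lemma 3.1.** *Let $X,Y,O$ be finitely valued random variables, where $X$ is a function of $O$ and $Y$ is independent of $X$. Suppose $\rho<1$ and $\|\mathbb E[h\mid O]\|_2\le\rho\|h\|_2$ for every $h(X,Y)$ with $\mathbb E[h\mid X]=0$.*

*Take $K$ independent copies, and let $N_\xi$ resample only the copies of $Y$. Let $f_j$ be a $\mathcal P$-valued function of the copies of $(X,Y)$, and let the other $f_i$ be $\mathcal P$-valued functions of the copies of $O$. Then replacing $f_j$ by $N_\xi f_j$ changes $\mathbb ER(f_1,\dots,f_k)$ by at most $\sqrt q\,\xi/(1-\rho)$.*

*Proof.* Write $L^2(X,Y)=H_0\oplus H_1$, where $H_0$ consists of the functions of $X$. Conditioning on $O$ fixes $H_0$. It maps $H_1$ into the orthogonal complement of $H_0$, with norm at most $\rho$.

Decompose $f_j=\sum_Sh_S$, where $h_S$ lies in $H_1$ in the coordinates of $S$ and in $H_0$ elsewhere. The functions $\mathbb E[h_S\mid O]$ are orthogonal and have norms at most $\rho^{|S|}\|h_S\|_2$. Also $N_\xi h_S=(1-\xi)^{|S|}h_S$. Since
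$$\rho^n\bigl(1-(1-\xi)^n\bigr)\le\xi n\rho^n\le\xi/(1-\rho),$$
we get $\|\mathbb E[f_j-N_\xi f_j\mid O]\|_2\le\xi/(1-\rho)$. Finally, $R(f_1,\dots,f_k)$ is the inner product of $f_j$ with an $O$-measurable vector in $[0,1]^q$. ∎

## 4. From dictatorship tests to satisfiable instances

A *test* $\mathcal D$ is a finite distribution over pairs $C=(R,\mu)$, where $\mu$ is supported on $R$ and has uniform marginals. All probabilities are rational. Write $\mathrm{Acc}_{\mathcal D}=\mathbb E_C\,\mathrm{Acc}_{R,\mu}$. The test is *$s$-sound* if there are $\gamma,\tau>0$, independent of $K$, such that $\max_a\mathrm{Inf}_a^\gamma(f)\le\tau$ implies $\mathrm{Acc}_{\mathcal D}(f)\le s$.

**Definition.** A *schedule* for a $k$-ary pair $(R,\mu)$ consists of maps $v,w:\operatorname{supp}\mu\to\mathbb Z_{\ge0}^k$ with two properties.

- **(S1)** For each $j$, the pair $(v_j(z),w_j(z))$ is independent of $z_j$ when $z\sim\mu$.
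- **(S2)** Let $z,z'\in\operatorname{supp}\mu$ and $t=v(z)-w(z')$. Suppose $S\subseteq[k]$ satisfies $t_x\le t_y$ for all $x\in S$ and $y\notin S$. Then the tuple equal to $z'$ on $S$ and to $z$ elsewhere belongs to $R$.

**Theorem 4.1.** *Assume UGC. Let $\mathcal D$ be an $s$-sound test in which every pair has a schedule. For every $\eta>0$ it is hard to distinguish $\mathrm{opt}=1$ from $\mathrm{opt}\le s+4\eta$, for instances whose constraints apply relations of $\mathcal D$ to distinct variables.*

### 4.1 The extended test

Let $k$ be the largest arity, and let $B\ge1$ bound all entries of the schedules. A *type* is a pair $(C,j)$, where $j$ is a position of $C$. Let $\Theta$ be the set of types, and let $\nu_{(C,j)}$ be the law of $(v_j(z),w_j(z))$. Put
$$L=\lceil k^2q|\Theta|/\eta^2\rceil,\quad\lambda_l=(2B+3)^{L+1-l},\quad N=B\sum_{l=1}^L\lambda_l,\quad M=2N+2 .$$
Summing a geometric series gives
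$$\lambda_i>2\Bigl(1+B\sum_{l>i}\lambda_l\Bigr)\qquad(1\le i\le L).\tag{6}$$

For a string $\theta\in\Theta^L$, a *time stamp* is the random vector
$$T=(T',T'')=D_0+\sum_{l=1}^L\lambda_lD_l+J\ \in\{0,\dots,M-1\}^2 .$$
The summands are independent: $D_0$ is uniform in $\{0,\dots,N\}^2$, $D_l$ has law $\nu_{\theta_l}$, and $J$ is uniform in $\{0,1\}^2$. Call the law of this sum $\kappa_\theta$.

The extended test makes one query for each position $j$ of a relation.

1. Draw $C=(R,\mu)$ from $\mathcal D$, and draw a uniform *level* $i\in[L]$.
2. Choose a string $\theta^j\in\Theta^L$ for each $j$. The entries at levels $l<i$ form a uniform string common to all $j$. At level $i$, set $\theta^j_i=(C,j)$. The entries at levels $l>i$ are all uniform and independent.
3. Independently for each label $a\in[K]$, draw $z(a)\sim\mu$ and build a stamp $T_j(a)$ for each string $\theta^j$. The summands $D_0,\dots,D_{i-1}$ are common to all $j$. At level $i$, use $D_i=(v_j(z(a)),w_j(z(a)))$. Draw the later summands and $J$ independently for each $j$.
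4. Query $F(\theta^j,z_j,T_j)$ for each $j$, and apply $R$.

A query contains only the sums $T_j(a)$ and not their summands. By (S1), given $C$, $i$ and the type strings, $z_j$ is independent of all the summands of $T_j$. In particular, $z_j$ is uniform and $T_j$ independently has law $\kappa_{\theta^j}^K$.

Let $\gamma,\tau$ witness that $\mathcal D$ is $s$-sound. For $\mathcal P$-valued $F$, define
$$I_a(F)=\mathbb E_{\theta\in\Theta^L}\ \mathbb E_{T\sim\kappa_\theta^K}\ \mathrm{Inf}_a^\gamma\bigl(F(\theta,\cdot,T)\bigr).$$

**Lemma 4.2.** *There is $\tau'>0$, independent of $K$, such that the extended test accepts $F$ with probability at most $s+3\eta$ whenever $\max_aI_a(F)\le\tau'$.*

*Proof.* **Step 1: smooth the stamps.** Fix $C$, $i$, the type strings and a position $j$, and consider a single label. We apply Lemma 3.1 with $X=z_j$, $Y=T_j$, and $O$ equal to all the randomness of this label except the summand $J$ of position $j$.

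Suppose $h(X,Y)$ is $O$-measurable. Then for every $c\in\Sigma$ and every $P$ in the support of $T_j-J$, the function $h(c,\cdot)$ is constant on $P+\{0,1\}^2$. That support is a union of translates of $\{0,\dots,N\}^2$, all containing $(N,N)$. It is therefore connected in the grid, and $h$ depends only on $X$. By finite dimensionality, the hypothesis of Lemma 3.1 holds with some $\rho<1$.

There are finitely many cases. So there is $\xi>0$, independent of $K$, such that replacing $F$ by $G=N_\xi F$ in every position changes the acceptance probability by at most $\eta$. Here $N_\xi$ resamples stamps from $\kappa_\theta$ and leaves $\theta$ and $z$ unchanged.

**Step 2: remove level $i$.** Regard $G$ as a function of $z\in\Sigma^K$ and the blocks
$$\omega_0=(D_0(a))_a,\qquad\omega_l=\bigl(\theta_l,(D_l(a))_a\bigr)\ \ (1\le l\le L),\qquad\omega_{L+1}=(J(a))_a .$$
In the *reference law*, $z$ and $\theta$ are uniform and the summands are drawn as in the definition of $\kappa_\theta$. The blocks and $z$ are then independent. Let $G_l=\mathbb E[G\mid z,\omega_0,\dots,\omega_l]$. This is a $\mathcal P$-valued martingale, so
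$$\sum_{l=1}^L\|G_l-G_{l-1}\|_2^2\le1 .$$

In the test, the blocks after level $i$ are independent across positions. By multilinearity we may replace $G$ by $G_i$ exactly.

Given $C$ and $i$, the arguments of $G_i$ in position $j$ have the reference law conditioned on $\theta_i=(C,j)$. That event has probability $1/|\Theta|$. By (5) and Cauchy–Schwarz over $i$, replacing $G_i$ by $G_{i-1}$ costs at most $k\sqrt{q|\Theta|/L}\le\eta$.

The common prefix $\omega_{<i}$ is independent of $C$ and of the tuples $z(a)$. Hence $F$ is accepted with probability at most
$$2\eta+\mathbb E_{i,\omega_{<i}}\,\mathrm{Acc}_{\mathcal D}\bigl(G_{i-1}(\cdot,\omega_{<i})\bigr).\tag{7}$$

**Step 3: bound the influences.** Fix $i$ and $\theta_1,\dots,\theta_{i-1}$. The rest of the prefix is $y=(y(a))_a$, where the tuples $y(a)=(D_0(a),\dots,D_{i-1}(a))$ are independent samples from one finite space.

Define $F_{i-1}$ from $F$ as $G_{i-1}$ was defined from $G$. Resampling a stamp amounts to resampling all its summands. Therefore $G_{i-1}=N_\xi F_{i-1}$, where $N_\xi$ now acts on $y$.

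Put $\varphi_a(y)=\mathrm{Inf}_a^\gamma(F_{i-1}(\cdot,y))^{1/2}$. Convexity gives
$$\mathrm{Inf}_a^\gamma(G_{i-1}(\cdot,y))^{1/2}\le N_\xi\varphi_a(y),\qquad\|\varphi_a\|_2^2\le|\Theta|^LI_a(F).$$
Also $\sum_a\|\varphi_a\|_2^2\le1/\gamma$. Take an exponent $p>2$ for which hypercontractivity holds in all of the finitely many spaces involved. By Markov's inequality,
$$\Pr_y\Bigl[\max_a\mathrm{Inf}_a^\gamma(G_{i-1}(\cdot,y))>\tau\Bigr]\le\tau^{-p/2}\sum_a\|\varphi_a\|_2^p\le\tau^{-p/2}\gamma^{-1}\bigl(|\Theta|^L\tau'\bigr)^{(p-2)/2}.$$
For small $\tau'$ this is at most $\eta$. The soundness of $\mathcal D$ then bounds (7) by $s+3\eta$. ∎

### 4.2 Proof of Theorem 4.1

Take a game from Theorem 3 with $r=4M$ and $\delta<\eta\gamma\tau'^2/4$. Both parameters are independent of $K$.

For each right vertex $x$ and each possible query $(\theta,z,T)$, introduce a variable $F_x(\theta,z,T)\in\Sigma$. To generate a constraint, choose a uniform left vertex $u$ and run the extended test. For each position $j$, choose an independent uniform edge $(u,x_j,\pi_j)$ and use the variable
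$$F_{x_j}\bigl(\theta^j,\ z_j\circ\pi_j^{-1},\ T_j\circ\pi_j^{-1}\bigr).$$
These variables are distinct, because the types $\theta^j_i=(C,j)$ differ. Listing all outcomes with their probabilities takes polynomial time.

**Completeness.** Let $\sigma_0,\sigma_1$ be the two labelings. Define a *clock*
$$\mathrm{cl}(x)=\Bigl\lfloor\tfrac12\min\{\mathrm{dist}(x,\partial\sigma_1),\,r\}\Bigr\rfloor-M .$$
With $a=\sigma_0(x)$ and $b=\sigma_1(x)$, set
$$F_x(\theta,z,T)=\begin{cases}z(b)&\text{if }T'(a)-T''(b)\le\mathrm{cl}(x),\\ z(a)&\text{otherwise.}\end{cases}$$
The difference $T'(a)-T''(b)$ lies strictly between $-M$ and $M$. Consider any constraint, generated at a left vertex $u$.

If $u\in\partial\sigma_1$, then every $x_j$ has clock $-M$, so all positions use $\sigma_0$. Since $u\notin\partial\sigma_0$, the answers form the tuple $z(\sigma_0(u))\in R$.

If $u\in\partial\sigma_0$, then every $x_j$ has clock $M$. Since $u\notin\partial\sigma_1$, the answers form the tuple $z(\sigma_1(u))\in R$.

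Otherwise both labelings satisfy all edges at $u$. Put $a=\sigma_0(u)$, $b=\sigma_1(u)$ and $\hat t_j=T_j'(a)-T_j''(b)$. The answers agree with $z(b)$ on $S=\{j:\hat t_j\le\mathrm{cl}(x_j)\}$ and with $z(a)$ elsewhere. The clocks of the $x_j$ are integers that differ by at most 1. So for $j\in S$ and $j'\notin S$,
$$\hat t_j\le\mathrm{cl}(x_j)\le\mathrm{cl}(x_{j'})+1\le\hat t_{j'} .$$

Let $t=v(z(a))-w(z(b))$. By construction,
$$\hat t_j=\text{(a term independent of $j$)}+\lambda_it_j+e_j,\qquad|e_j|\le1+B\sum_{l>i}\lambda_l .$$
By (6), $\hat t_j\le\hat t_{j'}$ forces $t_j\le t_{j'}$. Property (S2) now shows that the answers lie in $R$. Every constraint is satisfied.

**Soundness.** Fix an assignment, and regard its values as vertices of $\mathcal P$. Define
$$F_u(\theta,z,T)=\mathbb E_{(u,x,\pi)}\,F_x(\theta,z\circ\pi^{-1},T\circ\pi^{-1}).$$
By multilinearity, the value of the assignment is the average acceptance probability of $F_u$.

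Suppose this value exceeds $s+4\eta$. By Lemma 4.2, at least an $\eta$ fraction of the left vertices $u$ have a label $a$ with $I_a(F_u)>\tau'$. Give $u$ this label. By convexity, $I_{\pi(a)}(F_x)\ge\tau'/2$ on at least a $\tau'/2$ fraction of the edges $(u,x,\pi)$ at $u$.

Each $x$ has at most $2/(\gamma\tau')$ labels $b$ with $I_b(F_x)\ge\tau'/2$. Give $x$ a random such label, if there is one. In expectation this satisfies at least an $\eta\gamma\tau'^2/4>\delta$ fraction of the edges, which is impossible in the NO case. ∎

## 5. The tests

### 5.1 Hiding the noise

The usual tests add independent noise, which destroys perfect completeness. We instead perturb within the satisfying tuples, at a random rate. The random-rate idea is due to Håstad [Hås01]; see also [BKT17].

Call a distribution $U$ on $\Sigma^k$ *connected* if it has uniform marginals and, for each $j$, every function of $z_j$ that is determined by the other coordinates $z_{-j}$ is constant.

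**Lemma 5.1.** *Fix a finite family $\mathcal U$ of connected distributions of arity at most $k$, and fix $\eta>0$. There are $n$ and rationals $1>\zeta_1>\dots>\zeta_n>0$ and $1>\gamma_0>\dots>\gamma_n>0$ with the following property.*

*Let $(R,\mu,\mu_1,\dots,\mu_n)$ be random, with all distributions having uniform marginals. Suppose that for each $\ell$ we have $\mu_\ell\ge\zeta_\ell U$ for some $U\in\mathcal U$, and $\mathbb E\,d_{TV}(\mu,\mu_\ell)\le3\zeta_\ell$. Then for uniform $\ell\in[n]$, all $K$, and all $f:\Sigma^K\to\mathcal P$,*
$$\mathbb E\,\mathrm{Acc}_{R,\mu_\ell}(f)\le\mathbb E\,\mathrm{Acc}_{R,\mu}(N_{\gamma_{\ell-1}}f)+3\eta .$$

*Proof.* Take $n\ge k^2q/\eta^2$ and $\gamma_0=1/2$. We choose $\zeta_1,\gamma_1,\zeta_2,\gamma_2,\dots$ in that order, with $\zeta_\ell\le\eta^2\gamma_{\ell-1}/(12k^2q^2)$. Write $f_\ell=N_{\gamma_\ell}f$. We make three replacements.

*Replace $f$ by $f_\ell$.* By connectedness there is $c>0$, depending only on $\mathcal U$, such that $\min_g\mathbb E_U(h(z_j)-g(z_{-j}))^2\ge c\|h\|_2^2$ for all mean-zero $h$. Under $\mu_\ell$ this minimum is at least $c\zeta_\ell\|h\|_2^2$. So Lemma 3.1 applies with $X$ constant, $Y=z_j$, $O=z_{-j}$ and $\rho^2=1-c\zeta_\ell$. Choose $\gamma_\ell$ small enough that the replacement in all positions costs at most $\eta$.

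*Replace $f_\ell$ by $f_{\ell-1}$.* The multipliers $(1-\gamma_\ell)^{|S|}$ increase with $\ell$ and lie in $[0,1]$. Hence $\sum_\ell\|f_\ell-f_{\ell-1}\|_2^2\le1$. By (5), the average cost is at most $k\sqrt{q/n}\le\eta$.

*Replace $\mu_\ell$ by $\mu$.* Couple $z\sim\mu_\ell$ and $\tilde z\sim\mu$ so that they differ with probability $e=d_{TV}(\mu,\mu_\ell)$, independently for each label. The transition matrix $A$ from $z_j(a)$ to $\tilde z_j(a)$ is doubly stochastic, with diagonal entries at least $1-qe$. So $\|I-A\|\le2qe$.

The operator $A^{\otimes K}$ preserves each Efron–Stein subspace, and $\|I-A^{\otimes K}\|\le2qe|S|$ on the subspace of $S$. For $g=f_{\ell-1}$ this gives
$$\mathbb E\|g(z_j)-g(\tilde z_j)\|^2=2\langle g,(I-A^{\otimes K})g\rangle\le4qe/\gamma_{\ell-1}.$$
By (5) and Jensen's inequality, the cost is at most $kq\sqrt{12\zeta_\ell/\gamma_{\ell-1}}\le\eta$. ∎

### 5.2 A schedule for NAE

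Call a distribution *shift-invariant* if it is invariant under adding $(1,\dots,1)$.

**Lemma 5.2.** *If $R$ is an NAE clause of size $k\ge3$ and $\mu$ is a shift-invariant distribution on $R$, then $(R,\mu)$ has a schedule.*

*Proof.* Translating coordinates, we may assume the clause has no shifts. For each nonconstant $z$, choose distinct positions $c,p,n$ with $z_c\ne z_p$ and $z_c\ne z_n$. Such positions exist: take $c$ in a smallest colour class, whose complement has at least two elements. Make the choice depend only on the pattern of equalities in $z$.

Let $v(z)$ equal $5,3,1$ at $c,p,n$, and let $w(z)$ equal $5,2,2$ there. Both vanish elsewhere. These maps are constant on shift orbits, and $z_j$ is uniform on each orbit. This proves (S1).

For (S2), let $(c,p,n)$ belong to $z$ and $(c',p',n')$ to $z'$, and put $t=v(z)-w(z')$. We find pairs $W,W'$ of positions such that $z$ is nonconstant on $W$, $z'$ is nonconstant on $W'$, and
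$$t_y<t_x\quad\text{for all distinct }y\in W',\ x\in W.\tag{8}$$

- Suppose $c=c'$. Then $t_c=0$ and $t_p\ge1$. Any $y\in\{p',n'\}\setminus\{p\}$ has $t_y\le-1$. Take $W=\{c,p\}$ and $W'=\{c,y\}$.
- Suppose $c\ne c'$ and some $x$ lies in $\{p,n\}\cap\{p',n'\}$. Then $t_{c'}\le-2$, $t_x=\pm1$ and $t_c\ge3$. Take $W=\{c,x\}$ and $W'=\{c',x\}$.
- Suppose $c\ne c'$ and there is no such position. Pick $x\in\{p,n\}\setminus\{c'\}$ and $y\in\{p',n'\}\setminus\{c\}$. Then $t_c,t_x\ge1$ and $t_{c'},t_y\le-2$. Take $W=\{c,x\}$ and $W'=\{c',y\}$.

Let $S$ be as in (S2). Positions $x\in W\cap S$ and $y\in W'\setminus S$ would be distinct and satisfy $t_x\le t_y$, contrary to (8). So $W\cap S=\emptyset$ or $W'\subseteq S$. In either case the mixed tuple is nonconstant. ∎

### 5.3 Proof of Theorem 1

The basic SDP has a unit vector $\mathbf u_0$, a vector $\mathbf u_{x,c}$ for each variable $x$ and value $c$, and a distribution $\mu_C$ on assignments to each clause $C=R_C(x_1,\dots,x_k)$. It requires, for all positions $i,j$ of each clause,
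$$\langle\mathbf u_{x_i,c},\mathbf u_0\rangle=\Pr_{\mu_C}[z_i=c],\qquad\langle\mathbf u_{x_i,c},\mathbf u_{x_j,c'}\rangle=\Pr_{\mu_C}[z_i=c,\ z_j=c'].$$
It maximizes $\mathbb E_C\,\mu_C(R_C)$.

Let $\mathcal U$ consist of the uniform distributions $U_R$ on the relations of $\Lambda$. They are connected: as $k\ge3$, the other positions can satisfy the clause and leave position $j$ free. Take the parameters of Lemma 5.1.

Choose an instance $I$ with $\mathrm{sdp}(I)\ge1-\zeta_n$ and $\mathrm{opt}(I)\le\alpha(\Lambda)+\eta$. Average the Gram matrix and local distributions of an optimal solution over the $q$ global shifts. Every $\mu_C$ is then shift-invariant.

Move the mass of $\mu_C$ outside $R_C$ to $U_{R_C}$. Approximate the result within total variation $\zeta_n$ by a rational shift-invariant distribution $\mu_C'$ on $R_C$, and put
$$\mu_{C,\ell}=(1-\zeta_\ell)\mu_C'+\zeta_\ell U_{R_C}.$$
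Then $\mathbb E_C\,d_{TV}(\mu_C,\mu_{C,\ell})\le3\zeta_\ell$. Let $\mathcal D$ choose a clause $C$ by weight and a uniform $\ell$, and output $(R_C,\mu_{C,\ell})$. Every such pair has a schedule by Lemma 5.2.

We bound the soundness by Raghavendra's rounding argument. Suppose all influences $\mathrm{Inf}_a^{\gamma_n}(f)$ are sufficiently small. Then so are all $\mathrm{Inf}_a^{\gamma_{\ell-1}}(f)$. Fix $\ell$, and let $P$ be the polynomial of $N_{\gamma_{\ell-1}}f$ from Section 3. For independent standard Gaussian vectors $\mathbf g_a$, put
$$Y_x(a,c)=\tfrac1q+\bigl\langle\mathbf g_a,\ \mathbf u_{x,c}-\tfrac1q\mathbf u_0\bigr\rangle .$$
On each clause these have the same means and covariances as the indicators under $\mu_C$.

Assign each variable $x$ independently according to the projection of $P(Y_x)$ onto $\mathcal P$. The expected value of this assignment is at most $\mathrm{opt}(I)$. By invariance,
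$$\mathbb E_C\,\mathrm{Acc}_{R_C,\mu_C}(N_{\gamma_{\ell-1}}f)\le\mathrm{opt}(I)+\eta .$$
Lemma 5.1 shows that $\mathcal D$ is $(\alpha(\Lambda)+5\eta)$-sound. Since $\eta$ is arbitrary, Theorem 4.1 proves the main statement.

For (a), use the uniform distribution on the six satisfying tuples of NAE-3. It has a schedule by Lemma 5.2. Write $f$ as a function $g$ with values in $[-1,1]$. The acceptance probability is $\frac34-\frac34\mathrm{Stab}_{-1/3}(g)$. The Majority Is Stablest theorem for negative correlation [KKMO07, MOO10] gives
$$\mathrm{Stab}_{-1/3}(g)\ge1-\tfrac2\pi\arccos(-\tfrac13)-\eta$$
when all low-degree influences are small enough, and small noisy influences ensure this. The test is therefore $(\frac3{2\pi}\arccos(-\frac13)+\eta)$-sound. Apply Theorem 4.1.

For (b), [BHPZ, Section 3.3] constructs NAE-$\{3,5\}$-SAT instances with SDP value 1 and optimum at most $\frac{3(\sqrt{21}-4)}2+o(1)$. This bounds $\alpha(\Lambda)$. ∎

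### 5.4 Proof of Theorem 2

We start from the pairwise independent test of Austrin and Mossel [AM09], and perturb it by unit vectors as in [BKT17].

Choose distinct nonzero vectors $c_1,\dots,c_k\in\mathbb F_2^m$, where $2^m\le2k$. Let $\mu$ be the law of $(\langle x,c_j\rangle)_j$ for uniform $x$. It is pairwise independent with uniform marginals. Let $U$ be uniform on $0,e_1,\dots,e_k$ and their complements. It is connected, since $0$ and $e_j$ differ only at $j$.

The set $Z=\operatorname{supp}\mu\cup\operatorname{supp}U$ has at most $4k+2$ elements. Define
$$R=\{(z_1',\dots,z_j',z_{j+1},\dots,z_k):\ z,z'\in Z,\ 0\le j\le k\}.$$
Then $|R|\le(k+1)(4k+2)^2$.

Apply Lemma 5.1 to the family of translates of $U$, and put $\mu_\ell=(1-\zeta_\ell)\mu+\zeta_\ell U$. The test chooses uniform $\ell$ and $s\in\mathbb F_2^k$, and outputs $(R+s,\mu_\ell+s)$. Each pair has the constant schedule $v_j=j$, $w_j=0$: property (S1) is trivial, and the sets $S$ in (S2) are the prefixes of $[k]$.

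The distribution $\mu+s$ has the same first and second moments as the uniform distribution on $\mathbb F_2^k$. Apply invariance to both. If $f$ has sufficiently small influences and mean $p$, then
$$\mathrm{Acc}_{R+s,\mu+s}(N_{\gamma_{\ell-1}}f)\le(R+s)(p,\dots,p)+2\eta .$$
The average of $(R+s)(p,\dots,p)$ over $s$ is $|R|/2^k$. By Lemma 5.1, the test is $(|R|/2^k+5\eta)$-sound. Theorem 4.1 completes the proof. ∎
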